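\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}\newcommand{\p}{\mathfrak p}\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Avg}{Avg}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\rd}{rd}\DeclareMathOperator{\GL}{GL}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Moments of the number of integral points]{The moments of the number of integral points on elliptic curves tend to zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

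\begin{document}

\begin{abstract}
Alp\"oge and Ho showed that the $r$-th moment of the number of $S$-integral points on elliptic curves over a number field $K$, ordered by height, is bounded for $r\le\log_25$. We prove unconditionally, for all $K$ and $S$, that this moment tends to zero with a power saving for $0<r\le5.78$.

Assuming Vojta's height inequality, a proof of which has been announced by OpenAI, we determine every moment. For all $r>0$, the $r$-th moment over curves of height at most $T$ is asymptotic to $2^{r-1}c_K\prod_{\p\in S}(1+1/\Nm\p)\,T^{-1}$. This rests on a bound for individual curves, under the same assumption, that involves neither the rank nor the class group. Over $\Q$ it bounds the number of integral points on a minimal equation by an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $d$, let $S$ be a finite set of places containing the infinite ones, and let $\OO_S$ be the ring of $S$-integers. For $A,B\in\OO_K$ with $\Delta=-16(4A^3+27B^2)\ne0$, let $N_S(A,B)$ be the number of solutions in $\OO_S$ of
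\[ E_{A,B}:\ y^2=x^3+Ax+B. \]
We study this number for a single curve and on average.

Two of our three theorems assume Vojta's height inequality \cite{Voj98}, stated as (V) in \S\ref{sec:vojta}. A proof of (V) has been announced by OpenAI; see \cite[Theorem 2.2]{JOP}. We have not checked that proof, so we mark each result that depends on it. Theorem \ref{thm:zero} is unconditional.

We begin with a single curve.

\begin{theorem}\label{thm:uniform}
Assume {\rm(V)}. If $S$ contains every prime $\p$ with $\p^4\mid A$ and $\p^6\mid B$, then for all $\eps>0$,
\[ N_S(A,B)\le C(d,\eps)\,(1+\eps)^{|S|}, \]
where $C(d,\eps)$ depends only on $d$ and $\eps$.
\end{theorem}

The primes that must be put in $S$ divide $\Delta$. For arbitrary $S$ we therefore obtain from (V) the bound conjectured by Schmidt \cite{Sch}:
\begin{equation}\label{eq:schmidt}
N_S(A,B)\ll_{K,S,\eps}|\Nm\Delta|^\eps .
\end{equation}

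Alp\"oge and Ho \cite[Theorem 1.2]{AH} prove $N_S(A,B)\le2^{\rank E(K)}\,7^{128(2|S|+1)}\,|\mathrm{Cl}(\OO_S)[2]|$ when $S$ contains all primes whose squares divide $\Delta$. Unconditionally, \eqref{eq:schmidt} is known over $\Z$ with exponent $0.1117\ldots+\eps$ \cite{HV,BSTTTZ}, and for curves with a nontrivial rational torsion point \cite{Amo}. The $abc$ inequality gives a bound exponential in the rank and in $|S|$, by Hindry and Silverman \cite{HS}. Abramovich \cite{Abr} and Pacelli \cite{Pac} derive rank-free bounds from the Lang--Vojta conjecture, but only for points that remain integral after semistable reduction. Theorem \ref{thm:uniform} covers all integral points.

\medskip
We order the equations by the height $H(A,B)=\prod_{v\mid\infty}\max(\|A\|_v^{1/4},\|B\|_v^{1/6})$, where $\|\cdot\|_v$ is the normalized absolute value. We identify $(A,B)$ with $(u^4A,u^6B)$ for $u\in\OO_K^\times$, and write $\Avg_T$ for the average over the $\asymp T^{10}$ classes of height at most $T$.

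The main theorem of \cite{AH}, which extends \cite{Alp}, is that $\Avg_T(N_S^r)$ is bounded for $r\le\log_25=2.32\ldots$. The expectation recorded there is that the moments are in fact zero. We confirm this in a larger range. Let $\beta_0=0.2782\ldots$ be the Kabatiansky--Levenshtein exponent, denoted $\beta(0)$ in \cite{HV}.

\begin{theorem}\label{thm:zero}
For every $K$ and $S$ and every $0<r<(\log5)/\beta_0=5.784\ldots$, there is $\delta>0$ such that $\Avg_T(N_S^r)\ll T^{-\delta}$.
\end{theorem}

The same bound follows for any subfamily of positive lower density. With (V) we obtain all moments, with their leading terms.

\begin{theorem}\label{thm:asymp}
Assume {\rm(V)}. There is $c_K>0$, given by \eqref{eq:cK}, such that for every $S$ and every real $r>0$,
\[ \Avg_T(N_S^r)\sim\frac{2^{r-1}c_K}{T}\prod_{\p\in S}\Bigl(1+\frac1{\Nm\p}\Bigr)\qquad(T\to\infty). \]
\end{theorem}

\begin{remark}
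A bounded $r$-th moment forces $N_S(A,B)\ll H(A,B)^{10/r}$ for each curve. Any treatment of all moments must therefore prove $N_S\ll H^\eps$. We do not know how to do this without (V).
\end{remark}

Theorem \ref{thm:uniform} also applies to thin families. (For quadratic twists, see \cite{Chan,Choi}.)

\begin{corollary}\label{cor:families}
Assume {\rm(V)}. All moments of the number of integral points are bounded for the two families over $\Q$ with marked points in \cite{AH}, and for the curves $y^2=x^3+B$.
\end{corollary}

\subsection*{Method of proof}
As in \cite{AH}, we use Mordell's map from integral points to binary quartic forms that represent a unit. Theorem \ref{thm:zero} comes from showing that almost no quartic form represents an $S$-unit; see \cite{Faye} for earlier results of this type. We vary one coefficient of the form over a short progression and construct a single auxiliary polynomial for the whole progression. Each form with a very large solution gives a zero of high order of a fixed Wronskian, so there are few such forms. Auxiliary polynomials and Wronskians go back to Thue, and our differentiation of the roots resembles Osgood's method over function fields \cite{Osg}.

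For Theorem \ref{thm:uniform} we apply (V) to fibered powers, following Caporaso, Harris and Mazur \cite{CHM} and \cite{Abr}. We first blow up the zero section, as in Silverman's work on greatest common divisors \cite{Sil}. The exceptional divisor detects both additive reduction and large integral points. For Theorem \ref{thm:asymp} we also use (V) to separate points on different curves, an idea taken from Jeong, Oh and Park \cite{JOP}, and then apply the determinant method \cite{BP,HB}.

\subsection*{Notation}
The absolute value $|\cdot|_v$ extends a standard one on $\Q$, and $n_v=[K_v:\Q_v]/d$, so that $\|\cdot\|_v=|\cdot|_v^{dn_v}$. For a polynomial $g$, $|g|_v$ is the largest absolute value of a coefficient. The absolute logarithmic height is $h$. Outside Section \ref{sec:uniform}, implied constants may depend on $K$, $S$, $r$ and $\eps$. We use two standard counts.
\begin{itemize}
\item The number of elements of $\OO_S$ in a given disc of radius $\rho_v$ at each $v\in S$ is $\ll1+\prod_{v}\rho_v^{dn_v}$.
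\item A nonzero element of $\OO_S$ of height $O(\log T)$ has $\ll T^\eps$ divisors in $\OO_S$ of height $O(\log T)$.
\end{itemize}

Put $\tau_v=\max(|A|_v^{1/4},|B|_v^{1/6})$. Let $\cD\subset(K\otimes\mathbb R)^2$ be the set where $0<H\le1$ and $(\log\tau_v)_{v\mid\infty}$ lies, modulo the diagonal, in a fixed fundamental parallelepiped of the unit lattice. It is bounded, with boundary of measure zero. Dilate it by $(T^{4/d},T^{6/d})$, and let $\cB_T$ be the set of integral pairs in the dilate with $\Delta\neq0$. Every class of height at most $T$ is represented in $\cB_T$. All classes with $AB\ne0$ are represented equally often, and only $O(T^6)$ pairs have $AB=0$. Put $T_v=c_0T^{1/d}$ for $v\mid\infty$ and $T_v=1$ otherwise, with $c_0\ge1$ chosen so that $\tau_v\le T_v$ on $\cB_T$.

\section{Binary quartic forms that represent a unit}

Nothing in this section uses (V).

\subsection{Thue--Mahler equations}
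Let $X$ be large, and put $X_v=X$ for $v\mid\infty$ and $X_v=1$ otherwise. Let $\mathcal V(X)$ be the set of binary quartic forms $f$ over $K$ with $|f|_v\le X_v$ for all $v$. It has $\asymp X^{5d}$ elements. A \emph{solution} of $f$ is a pair $(p,q)\in\OO_S^2$ with $f(p,q)\in\OO_S^\times$, and its \emph{size} is $Y=\exp h(p:q)$.

\begin{proposition}\label{prop:thue}
There is $\delta>0$ such that, for every $C$, the number of $f\in\mathcal V(X)$ having a solution with $\log Y\le X^C$ is $\ll_CX^{5d-\delta}$.
\end{proposition}

Enlarging $S$ only adds solutions, so let $S$ consist of the places dividing $\pi\infty$ for some integer $\pi>1$. Let $M$ be the largest power of $\pi$ below $X^{1/2}$. There is $c>0$ with $|M|_v\le X^{-2c}X_v$ for all $v\in S$. We consider the pencil
\[ f_t=f+Mt\,y^4, \]
and abbreviate $f(x,1)$ to $f(x)$. Fix $\eta>0$ sufficiently small in terms of $K$ and $S$. Constants in exponents $O(\eta)$ will not depend on $\eta$.

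Let $a$ be the coefficient of $x^4$ in $f$. Call $f$ \emph{regular} if $f(x)$ has three distinct critical values and
\[ |a|_v\ge X^{-\eta}X_v,\qquad|\Delta(f)|_v\ge X^{-\eta}X_v^6\qquad(v\in S). \]

\begin{lemma}\label{lem:pencil}
Let $f\in\mathcal V(X)$ be regular. There are $\ll_CX^\eps$ elements $t\in\OO_K$, with $|t|_v\le X^\eta$ for $v\mid\infty$, such that $f_t$ has a solution with $X^{1/3}<Y\le\exp(X^C)$.
\end{lemma}

\begin{proof}
\emph{Step 1: sorting the solutions.} For $v\in S$, regularity shows that distinct roots $\alpha,\alpha'\in\mathbb C_v$ of $f(x)$ satisfy
\begin{equation}\label{eq:roots}
|\alpha|_v\le X^{O(\eta)},\qquad|\alpha-\alpha'|_v\ge X^{-O(\eta)},\qquad|f'(\alpha)|_v\ge X^{-O(\eta)}X_v .
\end{equation}
On the disc $|t|_v\le X^c$ we have $|Mt|_v\le X^{-c}X_v$. By Rouch\'e's theorem or Hensel's lemma, the roots of $f_t(x)$ are given there by four power series in $t$, and they satisfy \eqref{eq:roots} throughout.

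Let $(p,q)$ be a solution of $f_t$ as in the statement. Then $q\ne0$, and $p,q$ generate the unit ideal of $\OO_S$. Put $\beta=p/q$ and $m_v=\max(|p|_v,|q|_v)$, so that $Y=\prod_{v\in S}m_v^{n_v}$. Let $\delta_v$ be the minimum of $1$ and the distances from $\beta$ to the roots of $f_t$. By \eqref{eq:roots}, $|f_t(p,q)|_v\ge X^{-O(\eta)}X_vm_v^4\delta_v$. The product formula then gives $\prod_{v\in S}\delta_v^{n_v}\le Y^{-4}$.

Rounding exponents down, we sort the solutions into $O_C(\log X)$ classes. A class is specified by a number $Y_0\ge X^{1/3}$ and, for each $v\in S$, a root $\alpha_v(t)$ and an exponent $w_v\in\frac1{10|S|}\Z_{\ge0}$, with $3.9\le\sum n_vw_v\le4$. Putting $\theta_v=Y_0^{-w_v}$, its members satisfy
\[ Y_0<Y\le Y_0^{1.01},\qquad|\beta-\alpha_v(t)|_v\le\theta_v\quad\text{whenever }w_v>0. \]
Fix a nonempty class. If $w_v>0$, then $\beta\in K_v$ is strictly closer to $\alpha_v(t)$ than to the other roots. Hence the power series $\alpha_v$ is Galois invariant and has coefficients in $K_v$. From now on, $U\lesssim V$ means $U\ll Y_0^{O(\eta)}V$.

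\smallskip\emph{Step 2: an auxiliary polynomial.} Let $e\in\{1,2\}$ and put
\[ D=10\Bigl\lceil\frac{4d\log Y_0}{c\log X}\Bigr\rceil,\qquad\kappa_v=Y_0^{C_1\eta}\,\theta_v^{-1.1/(e+1)}\quad(v\in S), \]
where $C_1$ is large in terms of $K$ and $S$. Then $X^{-cD/10}\le\theta_v$ and $(2X^\eta)^D\lesssim1$. For $G\in K_v[t,x]$ with $\deg_tG<D$ and $\deg_xG\le e$, write $G(t,\alpha_v(t))=\sum_k\gamma_kt^k$. Cauchy's inequality gives
\begin{equation}\label{eq:cauchy}
|\gamma_k|_v\lesssim|G|_v\,X^{-c\max(0,k-D)}.
\end{equation}
Consider the convex body of those $G$ with $|G|_v\le\kappa_v$ and, if $w_v>0$, with $|\gamma_k|_v\le\kappa_v\theta_v$ for all $k<1.1D$. Cut the set $|G|_v\le\kappa_v/2$ into cells on which each of these $\gamma_k$ varies by at most $\kappa_v\theta_v$. Differences within a cell lie in the body, so by \eqref{eq:cauchy} its volume is at least
\[ \bigl(\kappa_v^{(e+1)D}\theta_v^{1.1D}Y_0^{-O(\eta D)}\bigr)^{dn_v}\ge Y_0^{\eta D}. \]
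The adelic form of Minkowski's theorem yields a nonzero $G\in\OO_S[t,x]$ lying in all these bodies. Using \eqref{eq:cauchy} for $k\ge1.1D$, we find
\begin{equation}\label{eq:aux}
|G(t,\cdot)|_v\lesssim\kappa_v,\qquad|G(t,\alpha_v(t))|_v\lesssim\kappa_v\theta_v\qquad(v\in S,\ |t|_v\le2X^\eta).
\end{equation}

Now take a solution in the class, with parameter $t_0$. Suppose that $g\in K[x]$ has degree at most $e$ and satisfies
\begin{equation}\label{eq:criterion}
|g|_v\lesssim\kappa_v,\quad|g(\alpha_v(t_0))|_v\lesssim\kappa_v\theta_v\quad(v\in S),\qquad\prod_{v\notin S}|g|_v^{n_v}\le Y_0^{1/3}.
\end{equation}
Then $g(\beta)=0$. Indeed, $|q^eg(\beta)|_v\lesssim\kappa_v\theta_vm_v^e$ for $v\in S$, so
\[ \prod_v|q^eg(\beta)|_v^{n_v}\lesssim Y_0^{1/3+1.01e-3.9(1-1.1/(e+1))}\le Y_0^{-0.1}, \]
and the product formula applies.

\smallskip\emph{Step 3: large $Y_0$.} Take $e=2$. Let $\xi_1,\dots,\xi_4$ be the roots of $f(x)+Mt$ over $\overline K(t)$. Their Galois group is $S_4$, since it is transitive and, by regularity, generated by transpositions. Put $\phi_j=G(t,\xi_j)/f'(\xi_j)$. These functions are nonzero, and they sum to zero because $\deg_xG\le2$. The $\overline K$-linear relations among them form an $S_4$-stable space, so there is no other relation. Hence the Wronskian $\mathcal W$ of $\phi_1,\phi_2,\phi_3$ is nonzero. Its square is a rational function of $t$ of degree $O(D)$.

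Expand the $\xi_j$ as power series at $t_0$, and for $k\ge0$ put
\[ g_k(x)=\sum_{j=1}^4\frac{\phi_j^{(k)}(t_0)}{k!}\cdot\frac{f_{t_0}(x)}{x-\xi_j(t_0)}\in K[x]. \]
Since $\sum\phi_j=0$, this has degree at most $2$. Its value at $\xi_j(t_0)$ is $f'(\xi_j(t_0))\phi_j^{(k)}(t_0)/k!$. Thus \eqref{eq:roots}, \eqref{eq:aux} and Cauchy's inequality on $|t-t_0|_v\le1$ give the first two conditions of \eqref{eq:criterion}, uniformly in $k$.

For $v\notin S$ put $b_v=|a\Delta(f_{t_0})|_v\le1$. By Hensel's lemma the $\xi_j$ converge on a disc $|t-t_0|_v<b_v^{O(1)}$, on which $|\xi_j|_v$ and $|f'(\xi_j)|_v^{-1}$ are at most $b_v^{-O(1)}$. So $|g_k|_v\le b_v^{-O(k+1)}$. Also $\prod_{v\notin S}b_v^{-n_v}\ll X^7$. The last condition of \eqref{eq:criterion} therefore holds for $k<k_0:=\lfloor c_1\log Y_0/\log X\rfloor$, where $c_1>0$ is a constant.

It follows that $g_k(\beta)=0$ for $k<k_0$. Equivalently, $\sum_j\phi_j(t)/(\beta-\xi_j(t_0))$ vanishes to order at least $k_0$ at $t_0$. The four coefficients are distinct, so this is a nontrivial combination of $\phi_1,\phi_2,\phi_3$. Hence $\mathcal W$ vanishes to order at least $k_0-2$ at $t_0$. If $k_0\ge3$, the class contains $\ll D/(k_0-2)\ll1$ values of $t_0$.

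\smallskip\emph{Step 4: the remaining $Y_0$.} Now $Y_0\le X^{O(1)}$ and $D=O(1)$. Take $e=1$ and write $G=Q(t)x-P(t)$. By \eqref{eq:aux} and \eqref{eq:criterion}, $G(t_0,\beta)=0$ throughout the class. Discarding $O(1)$ values of $t_0$, we may assume that $P,Q\in\OO_S[t]$ are coprime in $K[t]$, with coefficients of height $O(\log X)$. The ideal $(P,Q)$ of $\OO_S[t]$ contains a nonzero constant $\varrho$ of height $O(\log X)$.

We have $(P(t_0),Q(t_0))=z\cdot(p,q)$ with $z\in\OO_S$ dividing $\varrho$. So the value at $t_0$ of the polynomial $f(P,Q)+MtQ^4$ divides $\varrho^4$, which leaves $\ll X^\eps$ possible values. This polynomial is nonconstant: its degree is $4\deg P$ if $\deg P>\deg Q$, and $4\deg Q+1$ otherwise. Hence there are $\ll X^\eps$ values of $t_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:thue}]
After a unimodular linear change of the five coefficients, $\Delta$ has degree $6$ in one variable, with constant leading coefficient. A small value of $|\Delta|_v$ confines that variable to six discs of radius $\ll X^{-\eta/6}X_v$. The other failures of regularity make $a$ small or put $f$ on a fixed hypersurface. So $\ll X^{5d-\eta/6}$ forms are irregular.

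There are $\ll X^{2d/3}$ points $(p:q)$ with $Y\le X^{1/3}$. After scaling by an $S$-unit, a solution over such a point is a fixed pair of height $O(\log X)$. Then $f(p,q)$ has $\ll X^\eps$ possible values, so these solutions account for $\ll X^{4d+2d/3+\eps}$ forms.

To each remaining form $f$ attach the set of $f_t$ with $t\in\OO_K$ and $|t|_v\le X^\eta/2$ for $v\mid\infty$. These sets lie in $\mathcal V(2X)$ and have $\gg X^{d\eta}$ elements. By Lemma \ref{lem:pencil}, each meets $\ll X^\eps$ of the others. So there are $\ll X^{5d-d\eta+\eps}$ of them.
\end{proof}

\subsection{From integral points to reduced forms}
By \cite[Theorem 2.2]{BEG}, an $S$-integral point $(x_0,y_0)$ on a curve in $\cB_T$ satisfies
\begin{equation}\label{eq:baker}
h(x_0)\le T^{O(1)}.
\end{equation}

\begin{proposition}\label{prop:rare}
For some $\delta>0$, only $O(T^{10-\delta})$ pairs in $\cB_T$ have $N_S(A,B)>0$.
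\end{proposition}

\begin{proof}
Put $X=c_0^2T^{2/d}$, so that $X_v=T_v^2$. Let $P=(x_0,y_0)$ be $S$-integral. If $P$ is torsion, its order is bounded in terms of $K$ \cite{Mer}. The division polynomials then show that $x_0,y_0$ have bounded denominators and that $|x_0|_v\ll T_v^2$. This leaves $O(T^9)$ triples $(x_0,y_0,A)$, and they determine $B$. Otherwise we may assume $P\notin2E(K)$, since a rational half of an $S$-integral point is $S$-integral.

Mordell's form \cite[\S2.2]{AH}
\[ f_P=x^4-6x_0x^2y^2+8y_0xy^3-(4A+3x_0^2)y^4 \]
has invariants $I=-48A$ and $J=-1728B$. These are preserved by the action $g\cdot f=(\det g)^{-2}f((x,y)g)$ of $\GL_2$. The zeros of $f_P$ correspond to the halves of $P$, so none lies in $\PP^1(K)$.

For each $v\in S$ there is $g_v\in\GL_2(K_v)$ with $|g_v\cdot f_P|_v\ll X_v$. To see this, apply $\mathrm{diag}(T_v,1)$ to reduce to the case $T_v=1$. If $|x_0|_v\le2$ we are done. Otherwise put $z=y_0/x_0$ and $u=z^2-x_0=(Ax_0+B)/x_0^2$. Then
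\[ z^2f_P(x/z+zy,\,y)=z^{-2}x^4+4x^3y+6ux^2y^2+4z^2uxy^3+z^2(u^2+4B/x_0)y^4 \]
has bounded coefficients. Put $g_v=1$ for $v\notin S$.

By reduction theory \cite{God}, the adele $(g_v)$ is a scalar multiple of $\omega\,\mathrm{diag}(\sigma,1)\gamma$. Here $\omega$ lies in a compact set depending only on $K$, the real number $\sigma\ge1$ sits at the infinite places, and $\gamma\in\GL_2(K)$. Enlarge $S$ at the outset so that $\OO_S$ is principal and $\omega_v\in\GL_2(\OO_v)$ for $v\notin S$. We may then take $\gamma\in\GL_2(\OO_S)$. The form $f=\gamma\cdot f_P$ has a solution $(p,q)$, and multiplication by a fixed $S$-unit makes it integral. At infinite places its coefficients are
\[ \ll X\sigma^{-2},\quad X\sigma^{-1},\quad X,\quad X\sigma,\quad X\sigma^2. \]
The first coefficient is nonzero, so $\sigma^2\ll X$. Hence a dyadic range of $\sigma$ allows $\ll X^{5d}$ forms.

The $\gg\sigma^d$ forms $f(x+ny,y)$, with $n\in\OO_K$ and $|n|_v\le\sigma$ for $v\mid\infty$, are distinct, obey the same bounds and have the same invariants. Thus for any $\nu>0$, the range $\sigma>X^\nu$ contributes $\ll X^{5d-d\nu}$ pairs $(A,B)$.

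Suppose $\sigma\le X^\nu$. By covariance of the Hessian, $(p:q)$ is a zero of the nonzero form $f_{xx}f_{yy}-f_{xy}^2+144x_0f$. So $\log Y\le X^{O(1)}$ by \eqref{eq:baker}. Proposition \ref{prop:thue} bounds the number of these forms by $O(X^{(1+2\nu)(5d-\delta)})$. Taking $\nu$ small finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
Let $S'$ consist of $S$ and the primes dividing $\Delta$. By \cite[Theorem 3.8]{HV} with $t=0$, the number of $S'$-integral points of canonical height at most $\Lambda\ge1$ is
\[ \ll C_\eps^{|S'|}(1+\log\Lambda)^2e^{(\beta_0+\eps)\rank E(K)}. \]
Choose $r<r'<(\log5)/\beta_0$. With \eqref{eq:baker}, this gives $N_S^{r'}\ll T^\eps5^{\rank E(K)}$ on $\cB_T$. The $5$-Selmer group has bounded average size \cite{BS,BSW} (see \cite[Theorem 4.1]{AH}), so $\Avg_T(N_S^{r'})\ll T^\eps$. H\"older's inequality and Proposition \ref{prop:rare} give $\Avg_T(N_S^r)\ll T^{\eps-\delta(1-r/r')}$.
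\end{proof}

\section{Counting integral points without the rank}\label{sec:uniform}

In this section, constants depend only on $d$ and on the parameters $\eps,\eta$.

\subsection{Vojta's inequality on an elliptic surface}\label{sec:vojta}
Write $\rd F$ for the root discriminant of a number field $F$.

\medskip\noindent\textbf{(V)} \emph{Let $W$ be a smooth projective integral variety over a number field $k$. Let $D$ be a reduced normal crossings divisor, possibly empty, and $L$ a big divisor. Given $n\ge1$ and $\eta>0$, there is a proper closed $Z\subset W$ such that}
\[ h_{K_W+D}(P)\le N^{(1)}(D,P)+\log\rd k(P)+\eta\,h_L(P)+O(1) \]
\emph{for all algebraic points $P\notin Z$ with $[k(P):k]\le n$.}

\medskip\noindent
Here $N^{(1)}(D,P)=[k(P):\Q]^{-1}\sum\log\Nm\mathfrak q$. The sum is over the primes $\mathfrak q$ of $k(P)$ at which $P$ meets $D$, on a fixed model defined away from finitely many primes.

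For an affine point $P=(x,y)$ of $E=E_{A,B}$ put
\[ \lambda_v(P)=\log^+\frac{|x|_v^{1/2}}{\tau_v},\qquad h_0=\sum_vn_v\log\tau_v\ge0,\qquad h_1(P)=h_0+\sum_vn_v\lambda_v(P). \]
These quantities do not change when we extend the field or rescale the equation.

Let $W\to\PP^1$ be the rational elliptic surface $y^2=x^3+t^4x+(1-t)^6$, with zero section $O$ and fiber class $F$. Its discriminant has twelve simple zeros. So $W$ is smooth, its singular fibers are irreducible and nodal, $K_W=-F$, and $O+2F$ is ample.

Choose $a,b$ with $a^4=A$, $b^6=B$ and $a+b\ne0$. Rescaling by $a+b$ identifies $E$ with the fiber over $t=a/(a+b)$. A point $P\in E(K)$ becomes a point of $W$ whose field of definition $k_P$ lies in $K(a,b)$, and so has degree at most $24d$. On $W$, the $\lambda_v$ form a Weil function for $O$, and $h_0=h_F+O(1)$. The coordinates $t,x,y$ have height $O(1+h_1(P))$.

A field of degree at most $24d$ is generated by $O(1)$ members of any generating set. Bounding the discriminant of a primitive element, we obtain
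\begin{equation}\label{eq:disc}
\log\rd(k_{P_1}\cdots k_{P_m})\le C_2\bigl(1+\max_ih_1(P_i)\bigr),
\end{equation}
where $C_2$ does not depend on $m$.

\begin{proposition}\label{prop:many}
Assume {\rm(V)} and let $\eta>0$. There is $n_0$ such that every finite set $\Sigma\subset E(K)\setminus\{O\}$ with more than $n_0$ elements satisfies
\[ h_0+\sum_vn_v\min_{P\in\Sigma}\lambda_v(P)\le\eta\max_{P\in\Sigma}h_1(P)+O(1). \]
\end{proposition}

\begin{proof}
Take $m>2+(C_2+1)/\eta$, and let $W_m$ be the $m$-th fibered power of $W$ over $\PP^1$. \'Etale locally, $W_m$ is the product of a smooth variety with a normal toric complete intersection $u_1w_1=\dots=u_jw_j$. It is therefore Gorenstein with canonical singularities (compare \cite[\S3]{CHM}). Since $K_{W/\PP^1}=F$, its canonical class is $(m-2)F$.

The curve $O\times\dots\times O$ has codimension $m$ and lies in the smooth locus. Blow it up, with exceptional divisor $G$, and resolve the singularities. The resulting variety has canonical class
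\[ (m-2)F+(m-1)G+(\text{an effective divisor}), \]
and $\min_i\lambda_v(P_i)$ is a Weil function for $G$. Apply (V) with $D=0$, with $L$ the sum of the $m$ pullbacks of $O+2F$, and with $1/(2m)$ in place of $\eta$. By \eqref{eq:disc},
\begin{equation}\label{eq:tuple}
(m-2)\Bigl(h_0+\sum_vn_v\min_i\lambda_v(P_i)\Bigr)\le(C_2+1)\max_ih_1(P_i)+O(1)
\end{equation}
unless $(t,P_1,\dots,P_m)$ is a zero of a fixed polynomial $\Phi$ that does not vanish identically on $W_m$.

The polynomial $\Phi$ vanishes on only finitely many whole fibers. On each smooth one $h_0=O(1)$, and we apply (V) instead to the blowup of $E^m$ at the origin, whose canonical class is $(m-1)G$. Thus for every $E$, \eqref{eq:tuple} holds off the zeros of a polynomial of bounded degree that is nonzero on $E^m$. By B\'ezout's theorem in one factor at a time, this polynomial cannot vanish on $\Sigma^m$ once $|\Sigma|$ exceeds three times its degree. So some tuple from $\Sigma$ satisfies \eqref{eq:tuple}.
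\end{proof}

The next estimate is a form of Vojta's deduction of the Hall--Lang conjecture \cite[Chapter 5]{Voj87}.

\begin{proposition}\label{prop:one}
Assume {\rm(V)}. Every $P\in E(K)\setminus\{O\}$ satisfies
\[ h_1(P)\ll1+h_0+\log\rd k_P+\sum_{\p:\ \lambda_\p(P)>0}\log\Nm\p . \]
\end{proposition}

\begin{proof}
We have $h_{K_W+O}=h_1-2h_0+O(1)$. So (V), with $D=O$, $L=O+2F$ and $\eta=1/4$, proves the claim outside finitely many curves. On a horizontal curve $F$ is ample, so $h_1\ll1+h_0$. On each of the finitely many remaining smooth fibers, apply (V) with $D=L=O$.
\end{proof}

\subsection{The uniform bound}
\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Add the primes above $6$ to $S$, and let $s=|S|$. For an $S$-integral point $P$ put
\[ h_S=\sum_{v\in S}n_v\log\tau_v=h_0+\sum_{v\notin S}n_v\log\tau_v^{-1},\qquad\mu(P)=h_S+\sum_{v\in S}n_v\lambda_v(P). \]
For $v\notin S$ we have $0\le\lambda_v(P)\le\log\tau_v^{-1}$. Hence $h_1(P)\le\mu(P)\le h_S+h_1(P)$. By Northcott's theorem on $W$, only $O(1)$ points have $\mu(P)$ below any given constant. We discard those with $\mu(P)$ below a large constant, and those with $12P=O$.

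\smallskip\emph{There are $O(s)$ dyadic ranges.} Suppose $U\le\mu(P)<2U$, with $U$ a power of $2$. The field $K(a,b)$ has $O(1)$ subfields, so we may fix $k_P$. Put $u=1+h_S+\log\rd k_P$; then $u\ll U$ by \eqref{eq:disc}.

If $\lambda_\p(P)>0$, then $n_\p\lambda_\p(P)\ge(\log\Nm\p)/(12d)$. So the primes outside $S$ contribute $O(h_S)$ to the sum in Proposition \ref{prop:one}, and those in $S$ have $\log\Nm\p\le24dU$. Therefore
\[ U\ll u+\psi(U),\qquad\text{where }\psi(U)=\sum_{\p\in S,\ \log\Nm\p\le24dU}\log\Nm\p. \]
Either $U\asymp u$ or $\psi(U)\gg U$. Since $\sum_U\psi(U)/U\le48ds$, only $O(s)$ values of $U$ occur.

\smallskip\emph{Multiplication by $12$.} We have $x(12P)=\phi_{12}/\psi_{12}^2$, where numerator and denominator are weighted homogeneous in $\Z[x,A,B]$, of degrees $144$ and $143$ in $x$, and $\phi_{12}$ is monic. This gives $h_1(12P)\le144h_1(P)+O(1)$. It also gives $\lambda_v(12P)\ge\lambda_v(P)$ at finite places, and the same up to $O(1)$ at infinite places.

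For $v\notin S$ we claim that $\lambda_v(12P)\ge\log\tau_v^{-1}$. This is clear if $\tau_v=1$. Otherwise, by the hypothesis on $S$, the equation is minimal at $v$ and has additive reduction. The component group has order at most $4$, so $12P$ does not reduce to the cusp $(0,0)$. Thus $|x(12P)|_v\ge1$, as claimed. For any set $\Sigma$ of our points we conclude that
\begin{equation}\label{eq:overlap}
h_0+\sum_vn_v\min_{P\in\Sigma}\lambda_v(12P)\ge h_S+\sum_{v\in S}n_v\min_{P\in\Sigma}\lambda_v(P)-O(1).
\end{equation}

\smallskip\emph{One dyadic range.} Fix $U$, take $0<\gamma<1$ small in terms of $\eps$, and put $j=\lceil\gamma s\rceil$. If $h_S\ge U/2$, put all points of the range in one class. Otherwise the $j$ largest of the numbers $n_v\lambda_v(P)$, $v\in S$, have sum at least $\gamma U/2$. Rounding these down, we find integers $k_v\ge0$ with
\[ \sum_{v\in S}k_v=j,\qquad n_v\lambda_v(P)\ge k_v\,\frac{\gamma U}{4j}. \]
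Classify the points by the vector $(k_v)$. There are at most $\binom{s+j}{j}\le(2e/\gamma)^{\gamma s+1}\ll(1+\eps/2)^s$ classes.

For each class $\Sigma$, the right side of \eqref{eq:overlap} is at least $\gamma U/4-O(1)$, while $h_1(12P)\le288U+O(1)$. As $U$ is large, Proposition \ref{prop:many} with $\eta=\gamma/2000$ shows that $12\Sigma$ has at most $n_0$ elements. So $|\Sigma|\le144n_0$, and the total is $\ll s(1+\eps/2)^s\ll(1+\eps)^s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:families}]
The usual passage to a short Weierstrass equation preserves integrality and multiplies $\Delta$ by $6^{12}$. So a curve with marked points has $\ll2^{\#\{p\,:\,p^2\mid\Delta\}}$ integral points. Every power of this quantity has bounded average in both families \cite[\S4.2]{AH}. For $y^2=x^3+B$ the bound is $\ll2^{\#\{p\,:\,p^6\mid B\}}$, whose powers also have bounded averages.
\end{proof}

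\section{Asymptotics for all moments}

Let $P=(x,y)$ be an $S$-integral point on a curve in $\cB_T$. For $v\in S$, let $k_v\ge0$ be the least integer such that $R_v=2^{k_v}T_v$ satisfies $|x|_v\le4R_v^2$. Call $(k_v)$ the \emph{type} of $P$, and put $R=\prod_{v\in S}R_v^{dn_v}\ge T$. We always have $|y|_v\ll R_v^3$. If $k_v>0$, then $|x|_v\asymp R_v^2$ and $|y|_v\asymp R_v^3$.

\subsection{Small points}
\begin{lemma}\label{lem:small}
The number of triples $(A,B,P)$ of a given type with $R\le T^4$ is $\ll T^{10}/R+T^8$.
\end{lemma}

\begin{proof}
There are $\ll R^2$ choices of $x$. As $|y^2-x^3|_v\ll T_v^4R_v^2$, the coordinate $y$ lies in one of two discs of radius $\ll T_v^4/R_v$ at each $v\in S$. Given $x$ and $y$, the bounds on $A$ and $B$ confine $A$ to a disc of radius $\ll T_v^6/R_v^2$. The count is $\ll R^2(1+T^4/R)(1+T^6/R^2)$.
\end{proof}

\subsection{Large points}
\begin{lemma}\label{lem:box}
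Assume {\rm(V)}. Fix $C_0\ge1$ and a finite set $\mathcal G\subset K[z_1,\dots,z_l,x,y]$ containing $x$ and $y$. Let $T$ be large, and let $\mathbf z\in K^l$ and $\Sigma\subset\OO_S^2$ have coordinates of height at most $C_0\log T$. Suppose that for each $v\in S$ there are $g_v,g_v'\in\mathcal G$ and $J_v>0$ with
\[ |g_v|_v,\ |g_v'|_v\le C_0,\qquad\Bigl|\frac{\partial(g_v,g_v')}{\partial(x,y)}\Bigr|_v\ge J_v\qquad\text{on }\{\mathbf z\}\times\Sigma, \]
and that $\prod_{v\in S}J_v^{dn_v}\ge T^{1/2}$. Then $\Sigma$ lies on a curve over $K$ of degree $O_{\mathcal G,C_0}(1)$.
\end{lemma}

\begin{proof}
By noetherian induction, it suffices to treat $\mathbf z$ in some dense open subset of a given irreducible $V\subset\mathbb A^l$. Say $z_1,\dots,z_e$ is a transcendence basis on $V$, and fix $m>2d(2lC_0+1)$. Let $W'$ be a smooth projective model of $V\times(\mathbb A^2)^m$ on which $z_1,\dots,z_e$ and all $g(\mathbf z,x_i,y_i)$, $g\in\mathcal G$, are morphisms to $\PP^1$. The sum $L$ of their polar divisors is big.

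For any $\dim W'$ of these functions $\varphi_j$, the poles of $\bigwedge d\varphi_j$ are bounded by twice the sum of their polar divisors. So a fixed adelic metric on $K_{W'}$ satisfies
\[ \Bigl|\bigwedge_jd\varphi_j\Bigr|_v\le c_v\prod_j\max(1,|\varphi_j|_v)^2, \]
with $c_v=1$ for almost all $v$. At $v\in S$ use $z_1,\dots,z_e$ and the $m$ copies of $g_v,g_v'$. At other places use $z_1,\dots,z_e$ and the $x_i,y_i$. Comparing each choice with $dz_1\wedge\dots\wedge dz_e\wedge\bigwedge_i(dx_i\wedge dy_i)$ and summing over $v$ gives
\[ h_{K_{W'}}\ge\Bigl(\frac m{2d}-2lC_0\Bigr)\log T-O(1)\ge\log T-O(1) \]
at points of $\{\mathbf z\}\times\Sigma^m$ in a fixed dense open set. At the same points $h_L=O(\log T)$.

By (V) with $D=0$ and $\eta$ small, some fixed polynomial $\Phi$, nonzero on $V\times(\mathbb A^2)^m$, vanishes on $\{\mathbf z\}\times\Sigma^m$. For $\mathbf z$ in a dense open subset of $V$, we have $\Phi(\mathbf z,\cdot)\ne0$. If $\Sigma$ lay on no curve of degree $\deg\Phi$, then considering one factor at a time would give $\Phi(\mathbf z,\cdot)=0$.
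\end{proof}

\begin{proposition}\label{prop:large}
Assume {\rm(V)}. Only $O(T^{35/4+\eps})$ curves in $\cB_T$ have an $S$-integral point with $R>T^4$.
\end{proposition}

\begin{proof}
A prime with $\lambda_\p(P)>0$ lies in $S$ or divides $\Delta$, and $\log\rd K(a,b)\ll\log T$. So Proposition \ref{prop:one} gives $h(x),h(y)\ll\log T$, and there are $\ll T^\eps$ types. Fix a type with $R>T^4$ and a place $v_0$ with $k_{v_0}>0$. Put $\ell_v=T_v^6$ for $v\ne v_0$, and $\ell_{v_0}=T_{v_0}^6T^{-3/(dn_{v_0})}$. Then $\prod_{v\in S}\ell_v^{dn_v}\asymp T^3$.

There are $\ll T^4$ values of $A$. The values of $B$ are covered by $\ll T^3$ boxes $|B-B_0|_v\ll\ell_v$ $(v\in S)$, each centered at one of them. Fix $A$ and a box, and let $\Sigma$ be the resulting set of points $(x,y)$. It suffices to show that $u=y^2-x^3-Ax-B_0$ takes $\ll T^{7/4}$ values on $\Sigma$.

Choose rational numbers $\alpha_v,\beta_v$ of height $O(\log T)$ with $|\alpha_v|_v\asymp R_v^{-1}$ and $|\beta_v|_v\asymp\ell_v^{-1}$. Take these, $A$ and $B_0$ as the parameters $\mathbf z$, and put
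\[ (g_v,g_v')=(\alpha_v^2x,\ \beta_vu)\ \text{ if }k_v>0,\qquad(g_v,g_v')=(\alpha_v^2x,\ \alpha_v^3y)\ \text{ if }k_v=0. \]
In both cases the Jacobian has size $\asymp R_v/\ell_v$. As $R/T^3>T$, Lemma \ref{lem:box} places $\Sigma$ on a curve of bounded degree.

Consider a $K$-irreducible component on which $u$ is nonconstant. The rational elliptic surface $y^2=x^3+Ax+B_0+u$ has a fiber of type $\mathrm{II}^*$ at $u=\infty$, so it has no nonzero section \cite{Shi}. Hence one of the coordinates $w\in\{x,y\}$ satisfies an irreducible equation $G(u,w)=0$ of bounded degree with $\deg_wG\ge2$.

If more than $(\deg G)^2$ pairs $(u,w)$ occur, they determine $G$ up to a scalar. So we may take $G$ integral, with coefficients of height $O(\log T)$. Discard the $O(1)$ pairs with $\partial_wG=0$. For each other pair, $\partial_wG$ is nonzero modulo one of $O(1)$ fixed primes $\p$ of norm $\asymp T^{7/4}$. This sorts the pairs into $\ll T^{7/4}$ residue classes, on each of which $w$ is given by a $\p$-integral power series in $u$ about a point of the class.

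Evaluate the monomials $u^iw^j$, with $i<k$ and $j\le1$, at $2k$ pairs from one class. Their determinant is an $S$-integer divisible by $\p^{k(2k-1)}$. The product of its normalized absolute values over $S$ is $\ll_kT^{3k(k-1)+O(k)}$. Since $2\cdot\frac74>3$, the determinant vanishes for a large fixed $k$. So the class lies on a curve of bounded degree that is at most linear in $w$. This curve meets $G=0$ in $O(1)$ points.
\end{proof}

\subsection{The main term}
Give $\mathbb R$ Lebesgue measure, $\mathbb C$ twice Lebesgue measure, and each $\OO_v$ volume $1$. Let $\Omega(A,B)$ be the volume of $\prod_{v\mid\infty}E_{A,B}(K_v)$ for the form $dx/2y$, and put
\begin{equation}\label{eq:cK}
c_K=\frac1{|\mathrm{Disc}\,K|^{1/2}\,\mathrm{vol}(\cD)}\int_{\cD}\Omega(A,B)\,dA\,dB .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:asymp}]
By \eqref{eq:schmidt}, $N_S\ll T^\eps$ on $\cB_T$. So any set of $O(T^{9-\delta})$ curves with $\delta>0$ is negligible in every moment. In particular we may average over $\cB_T$, which has $\sim|\mathrm{Disc}\,K|^{-1}\mathrm{vol}(\cD)T^{10}$ elements.

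First let $r=1$. Fix $k$ and count triples $(A,B,P)$ with all $k_v\le k$. Apart from $O_k(T^6)$ triples with $\Delta=0$, these are the points $(x,y,A)\in K^3$ of an adelic region. Its finite part is fixed, compact and open. Its infinite part is a fixed bounded Jordan measurable set, dilated by $(T^{2/d},T^{3/d},T^{4/d})$. So the count is asymptotic to $|\mathrm{Disc}\,K|^{-3/2}$ times the volume, which is a constant multiple of $T^9$.

We compute the limit of this constant as $k\to\infty$, using $dx\,dy\,dA=|dx/2y|\,dA\,dB$. The infinite places give $\int_{\cD}\Omega$. At a prime $\p$, the triples with $x,y,A$ integral have volume $1$. If $\p\in S$ we must add the kernel of reduction, which has volume $1/\Nm\p$ for every integral $(A,B)$. The limit is finite by Lemma \ref{lem:small}.

By Lemma \ref{lem:small} and Proposition \ref{prop:large}, the omitted types contribute $O(2^{-k}T^9+T^{35/4+\eps})$ triples. Letting $k\to\infty$ proves the case $r=1$.

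It remains to show that $N_S\in\{0,2\}$ for all but $O(T^{44/5+\eps})$ curves, since this gives
\[ \sum_{\cB_T}N_S^r=2^{r-1}\sum_{\cB_T}N_S+O(T^{44/5+\eps}). \]
Lemma \ref{lem:small} and Proposition \ref{prop:large} dispose of the curves having a point with $R>T^{6/5}$. For the other curves there are $\ll T^{12/5+\eps}$ possible values of $x$ and $\ll T^{18/5+\eps}$ of $y$. A curve having a point with $y=0$ is determined by $(x,A)$, so there are $\ll T^{32/5+\eps}$ of these.

Any other curve with $N_S\notin\{0,2\}$ has points $(x,y)$ and $(x',y')$ with $x\ne x'$, and
\[ (y-y')(y+y')=(x-x')(x^2+xx'+x'^2+A). \]
If the right side is nonzero, each of the $\ll T^{44/5+\eps}$ triples $(x,x',A)$ allows $\ll T^\eps$ pairs $(y,y')$, by the divisor bound. If it is zero, then $(x,x',y)$ determines the curve, and there are $\ll T^{42/5+\eps}$ possibilities.
\end{proof}

\end{document}
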